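\documentclass[11pt]{amsart}

\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcommand{\G}{\mathbb{G}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}_0}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\cb}{\mathrm{cb}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sign}{sign}

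\begin{document}

\title[Fourier series and multipliers on $q$-deformed Lie groups]{The critical exponent for Fourier series and central multipliers on $q$-deformed compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G_q$, $0<q<1$, be the $q$-deformation of a simply connected compact simple Lie group of type $A$, $D$ or $E$, and let $\kappa+1$ be its Coxeter number. We prove that Fourier series converge in $L^p(G_q)$, $1<p<\infty$, if and only if $\kappa|1-2/p|<1$. In this range the completely bounded central Fourier multipliers of $L^p(G_q)$ are exactly those of the maximal torus. This gives Mikhlin and Littlewood--Paley theorems, and a Hardy--Littlewood inequality with its exact range of validity. For $SU_q(2)$ the range is $1<p<\infty$, and for $SU_q(3)$ it is $4/3<p<4$. Beyond the critical exponent we show that every bounded central multiplier is asymptotically constant along rays in the Weyl chamber, at a uniform exponential rate. Consequently no central summability method converges there, and in rank at least two the representation category of $G_q$ is not weakly amenable.
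\end{abstract}

\maketitle

\section{Introduction}

Two theorems of the 1920s underlie $L^p$ Fourier analysis on the circle. M.~Riesz \cite{Ri} showed that Fourier series converge in $L^p(\TT)$ for $1<p<\infty$. Hardy and Littlewood \cite{HL} found that the terms $E_nf=\widehat f(n)z^n$ of the series satisfy
\begin{equation}\label{EQ:HL-circle}
\sum_{n\in\ZZ}(1+|n|)^{p-2}\|E_nf\|_{L^p(\TT)}^p\le C_p\|f\|^p_{L^p(\TT)},\qquad 1<p\le2.
\end{equation}
Riesz's theorem does not survive the passage to a compact semisimple Lie group $G$. There, polyhedral partial sums fail to converge in $L^p(G)$ for every $p\neq2$ \cite{ST}, and multiplier theorems ask for a number of derivatives of the symbol governed by the dimension of $G$, see \cite{RW}.

On compact quantum groups, inequalities of Hardy--Littlewood type were studied by Youn \cite{Yo1} in the Kac case, and by Akylzhanov, Majid and Ruzhansky \cite{AMR}, whose main example is the non-Kac quantum group $SU_q(2)$. The multiplier theorems of \cite{AMR}, and those of Zhang \cite{Zh} for tracial Haar weights, concern maps $L^{p_1}\to L^{p_2}$ with $p_1\le2\le p_2$. They use only the size of the symbol, and so do not address boundedness on a single $L^p$ with $p\neq2$. For the $q$-deformations $G_q$, results on lacunary and central series \cite{Wa,Yo2} show that $L^p(G_q)$ can be very unlike $L^p(G)$. Central multipliers have mostly been studied at $p=\infty$. De Commer, Freslon and Yamashita \cite{DFY} constructed a completely bounded central approximate identity for $SU_q(2)$. Arano \cite{Ar} discovered central property (T) in higher rank, which excludes completely positive ones. Arano, de Laat and Wahl \cite{ALW} proved that completely bounded central multipliers have a limit at infinity when the centre is trivial. We know of no earlier theorem of Riesz or Mikhlin type on $L^p(G_q)$, even for $SU_q(2)$.

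We prove such theorems and find the exponent at which they break down. Let $G$ be simply connected and simple, of type $A$, $D$ or $E$ and rank $r$, with maximal torus $T$. Let $\kappa$ be the height of the highest root, that is, the Coxeter number minus one. Write $E_\lambda$ for the projection onto the Peter--Weyl component of highest weight $\lambda=(\lambda_1,\dots,\lambda_r)$. Our main result is that, for $0<q<1$ and
\begin{equation}\label{EQ:range}
\frac{2\kappa}{\kappa+1}<p<\frac{2\kappa}{\kappa-1},
\end{equation}
every function $\sigma$ on the dominant weights satisfies
\begin{equation}\label{EQ:main}
\Big\|\sum_\lambda\sigma(\lambda)E_\lambda\Big\|_{\cb(L^p(G_q))}\asymp\|\sigma\|_{\cb(L^p(T))}.
\end{equation}
On the right, $\sigma$ is extended by zero and acts as an ordinary Fourier multiplier on $T$. In particular Fourier series converge in $L^p(G_q)$, in contrast with the case $q=1$. If also $p\le2$, we obtain the analogue of \eqref{EQ:HL-circle},
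\begin{equation}\label{EQ:HL}
\sum_\lambda\ \prod_{j=1}^r(1+\lambda_j)^{p-2}\,\|E_\lambda f\|^p_{L^p(G_q)}\le C\|f\|^p_{L^p(G_q)}.
\end{equation}
These three statements fail for every $p\in(1,\infty)$ outside \eqref{EQ:range}, including the endpoints. Strictly outside the range we prove the rigidity estimate
\begin{equation}\label{EQ:rigid}
|\sigma(\lambda+\alpha_i)-\sigma(\lambda)|\le Ce^{-c\min_j\lambda_j}\Big\|\sum_\mu\sigma(\mu)E_\mu\Big\|_{L^p(G_q)\to L^p(G_q)}
\end{equation}
for all simple roots $\alpha_i$. This is a compact quantum counterpart of the theorem of Lafforgue and de la Salle \cite{LS} on $SL_3$ for $p>4$. For $SU_q(n)$ our critical exponent is $2+2/(n-2)$, which also appears in the necessary conditions for multipliers on $SL_n(\mathbb R)$ in \cite{PRS}. In our setting \eqref{EQ:main} shows that it is optimal.

The paper runs as follows. Section~2 recalls Soibelman's realisation of $G_q$ by matrix-valued functions on $T$. In Section~3 we state the two main theorems, and write every central multiplier as an average of a multiplier of $T$ conjugated by the multiplicative unitary. Section~4 factorises this unitary into copies of two explicit operators, each concentrated along a piecewise linear map with tails of order $q^{|k|}$. In Section~5 we show that a deviation by $k$ changes the exponent $H$ in the Haar density $q^{2H}$ by at most $\kappa|k|$. Comparing these two rates gives \eqref{EQ:range}. Section~6 shows that the worst case occurs and proves \eqref{EQ:rigid}. Section~7 contains the applications. The types $B$, $C$, $F$, $G$ are not treated.

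\section{Preliminaries}

Let $G$, $T$, $r$, $\kappa$ be as above, fix $0<q<1$ and put $\G=G_q$. Constants may depend on $G$, $q$ and $p$. We denote by $P$ the weight lattice, by $P_+$ the dominant weights, by $\rho$ the half sum of the positive roots, and by $W$ the Weyl group, with simple reflections $s_i$ and longest element $w_0$ of length $N$. We normalise $(\alpha_i,\alpha_i)=2$ and write
\[
\lambda_i=(\lambda,\alpha_i),\qquad \lambda_{\min}=\min_i\lambda_i .
\]
Thus $\kappa$ is the largest value of $(\rho,\alpha)$ on the roots. The character of $T$ attached to $\nu\in P$ is $t\mapsto t^\nu$.

The Hopf $*$-algebra $\CC[\G]$ has a basis of matrix coefficients $u^\lambda_{xy}$, where $\lambda\in P_+$ and $x,y$ run over an orthonormal weight basis of the irreducible module of highest weight $\lambda$. We use the same letter for a basis vector and its weight, and call $x$ and $y$ the left and right weights of $u^\lambda_{xy}$. The universal and reduced completions of $\CC[\G]$ coincide and are denoted by $C(\G)$. The $u^\lambda_{xy}$ are orthogonal for the Haar state $h$, and
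\begin{equation}\label{EQ:PW}
h\big((u^\lambda_{xy})^*u^\lambda_{xy}\big)=\frac{q^{-2(\rho,x)}}{d_\lambda},\qquad
d_\lambda=q^{-2(\rho,\lambda)}\prod_{\alpha>0}\frac{1-q^{2(\lambda+\rho,\alpha)}}{1-q^{2(\rho,\alpha)}}.
\end{equation}
Part of the literature uses the opposite set of positive roots. For representations or functionals we write $\pi*\pi'=(\pi\otimes\pi')\circ\Delta$. Each $t\in T$ defines a character $\chi_t(u^\lambda_{xy})=\delta_{xy}t^x$, and $f|_T$ is the function $t\mapsto\chi_t(f)$.

On $\ell^2(\NN)$ let $\sa e_n=\sqrt{1-q^{2n+2}}\,e_{n+1}$ and $\sg e_n=q^ne_n$. The formula
\begin{equation}\label{EQ:pi}
\pi\begin{pmatrix}u_{++}&u_{+-}\\u_{-+}&u_{--}\end{pmatrix}=\begin{pmatrix}\sa&\sg\\-q\sg&\sa^*\end{pmatrix}
\end{equation}
defines a representation of $\CC[SU_q(2)]$. Composing it with restriction to the subgroup attached to $\alpha_i$ gives a representation $\pi_i$ of $\CC[\G]$. From \eqref{EQ:pi},
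\begin{equation}\label{EQ:shift}
\langle\pi_i(u^\lambda_{xy})e_c,e_{\tilde c}\rangle=0\quad\text{unless}\quad y=s_ix+(\tilde c-c)\alpha_i .
\end{equation}
Equivalently,
\begin{equation}\label{EQ:Z}
\pi_i*\chi_t=Z_t(\chi_{s_it}*\pi_i)(\cdot)Z_t^*,\qquad Z_te_c=t^{c\alpha_i}e_c.
\end{equation}
For a word $\bw=(w_1,\dots,w_M)$ in the letters $1,\dots,r$ we put $\pi_\bw=\pi_{w_1}*\dots*\pi_{w_M}$, acting on $\HH_\bw=\ell^2(\NN^M)$. A \emph{reduced word} will always mean a reduced word $\bi=(i_1,\dots,i_N)$ for $w_0$. For $b\in\NN^N$ we then set
\[
\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k},\qquad\beta(b)=\sum_kb_k\beta_k,\qquad H(b)=(\rho,\beta(b)).
\]
By \eqref{EQ:shift}, the operator $\pi_\bi(u^\lambda_{xy})$ changes $\beta(b)$ by $x-w_0y$.

The three parts of the next theorem are taken from \cite{So}, \cite{NT} and \cite{RY} respectively. By \eqref{EQ:Z} the character $\chi_t$ can be placed on either side of $\pi_\bi$.

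\begin{thm}\label{THM:model}
Let $\bi$ be a reduced word.
\begin{enumerate}
\item The representation $\pi_\bi$ is irreducible, and its equivalence class does not depend on $\bi$. With a suitable choice of phase, $a_\lambda=u^\lambda_{\lambda,w_0\lambda}$ acts by $\pi_\bi(a_\lambda)e_b=q^{(\lambda,\beta(b))}e_b$.
\item Sending $f$ to the function $t\mapsto(\chi_t*\pi_\bi)(f)$ embeds $C(\G)$ in $C(T;B(\HH_\bi))$. The image contains all continuous functions with values in the compact operators.
\item Under this embedding $h(f)=\int_T\Tr(Df(t))\,dt$, where $De_b=D_be_b$, $D_b=D_0\,q^{2H(b)}$ and $\sum_bD_b=1$.
\end{enumerate}
\end{thm}

Hence the noncommutative space $L^p(\G)$ is $L^p(T;S_p)$, where $S_p$ is the Schatten class on $\HH_\bi$. It contains $C(\G)$ through $f\mapsto fD^{1/p}$, so that
\[
\|f\|_{L^p(\G)}=\|fD^{1/p}\|_{L^p(T;S_p)}.
\]
Let $e_{bb'}$ be the matrix units. The functions $t^\nu e_{bb'}$ form an orthonormal basis of $L^2(T;S_2)$, indexed by
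\[
(\nu,b,b')\in\Lambda=P\times\NN^N\times\NN^N,
\]
and $\nu$ is the left weight. We call $b$ the row index and $b'$ the column index.

The completely bounded norm of an operator $A$ on an $L^p$-space is the supremum of the norms of $A\otimes\id$ on matrix-valued elements, with the Schatten $p$-norm on the matrix factor. For a function $\varphi$ on a lattice we write $\|\varphi\|_{M_p}$ for its completely bounded norm as a Fourier multiplier on $L^p$ of the dual torus. For $1<p<\infty$ we have the following standard facts.
\begin{itemize}
\item[(M1)] The norm $\|\cdot\|_{M_p}$ is submultiplicative and equals $1$ on characters. Moreover $\|\varphi\circ\ell\|_{M_p}\le\|\varphi\|_{M_p}$ for every affine map $\ell$ between lattices.
\item[(M2)] On $\ZZ$ one has $\|\varphi\|_{M_p}\le C(\sup|\varphi|+\sum_n|\varphi(n+1)-\varphi(n)|)$.
\item[(M3)] For $\varphi$ on $P\times\ZZ^{2N}$, the map $t^\nu e_{bb'}\mapsto\varphi(\nu,b,b')t^\nu e_{bb'}$ has completely bounded norm at most $\|\varphi\|_{M_p}$ on $L^p(T;S_p)$.
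\end{itemize}
Here (M2) follows from the boundedness of the Riesz projection on $L^p(\TT;S_p)$, see \cite[Chapter~5]{HNVW}. Property (M3) and the last part of (M1) follow by transference: if a torus acts by complete isometries $\tau_s$, one applies the multiplier to the function $s\mapsto\tau_sf$. For (M3) the action is by translation in $t$ and by left and right multiplication with diagonal unitaries. A \emph{half-space} will mean a set $\{\ell\ge0\}$ with $\ell$ affine and integer valued. By (M1) and (M2), indicator functions of half-spaces are uniformly bounded in $M_p$.

\section{Central Fourier multipliers}

\begin{defn}
For $\sigma\colon P_+\to\CC$, the central Fourier multiplier with symbol $\sigma$ is the operator $A_\sigma=\sum_\lambda\sigma(\lambda)E_\lambda$ on $\CC[\G]$, that is, $A_\sigma u^\lambda_{xy}=\sigma(\lambda)u^\lambda_{xy}$. We extend $\sigma$ to $P$ by zero.
\end{defn}

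These are the left Fourier multipliers of \cite{AMR} that are also right Fourier multipliers. From now on we put
\[
\theta=1-\frac2p,
\]
so that \eqref{EQ:range} reads $\kappa|\theta|<1$.

\begin{thm}[Multiplier theorem]\label{THM:upper}
Let $1<p<\infty$ and $\kappa|\theta|<1$. Then for all $\sigma\colon P_+\to\CC$ we have
\[
C^{-1}\|\sigma\|_{M_p}\le\|A_\sigma\|_{\cb(L^p(\G))}\le C\|\sigma\|_{M_p}.
\]
\end{thm}

\begin{thm}[Rigidity theorem]\label{THM:rigid}
Let $1<p<\infty$ and $\kappa|\theta|\ge1$. There is a sequence $\varepsilon(n)$ decreasing to $0$ such that
\[
|\sigma(\lambda+\alpha_i)-\sigma(\lambda)|\le\varepsilon(\lambda_{\min})\,\|A_\sigma\|_{L^p(\G)\to L^p(\G)}
\]
for all $\sigma$, all $\lambda\in P_+$ and all $i$. If $\kappa|\theta|>1$, one can take $\varepsilon(n)=Ce^{-cn}$ with $c>0$.
\end{thm}

The proofs are given in Sections~5 and~6. We first express both statements in terms of matrices. If $\sigma$ is bounded, $A_\sigma$ is a bounded operator on $L^2(\G)=\ell^2(\Lambda)$. We let $H$ act on this space as multiplication by $H(b)$, where $b$ is the row index.

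\begin{lem}\label{LEM:matrix}
Let $1<p<\infty$. Then $A_\sigma$ is bounded on $L^p(\G)$ if and only if $\sigma$ is bounded and the $\Lambda\times\Lambda$ matrix
\begin{equation}\label{EQ:conj}
q^{-\theta H}A_\sigma q^{\theta H}
\end{equation}
defines a bounded operator on $L^p(T;S_p)$. In that case the two operators coincide.
\end{lem}

\begin{proof}
The numbers $\sigma(\lambda)$ are eigenvalues, so $\sup|\sigma|\le\|A_\sigma\|$. For $f\in C(\G)$, the coordinates of $fD^{1/p}$ are those of $fD^{1/2}$ multiplied by a constant times $q^{-\theta H(b')}$. Since $A_\sigma$ preserves left and right weights, it preserves $\nu$ and $H(b)-H(b')$. So it makes no difference in \eqref{EQ:conj} whether $H$ is applied to $b$ or to $b'$.

If $A_\sigma$ is bounded on $L^p(\G)$, approximate $t^\nu e_{bb'}\in C(\G)$ uniformly by elements of $\CC[\G]$. Passing to the limit in $L^p$ and in $L^2$ shows that the matrix of $A_\sigma$ on $L^p(T;S_p)$ is \eqref{EQ:conj}. Conversely, let \eqref{EQ:conj} be bounded and let $f\in\CC[\G]$. The truncations $fD^{1/p}1_{\{H\le n\}}$ have finitely many non-zero coordinates and converge to $fD^{1/p}$ in $L^p$, and the same holds with $2$ in place of $p$. Comparing coordinates in the limit, we see that \eqref{EQ:conj} sends $fD^{1/p}$ to $(A_\sigma f)D^{1/p}$.
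\end{proof}

Taking adjoints in \eqref{EQ:conj} shows that the norm of $A_\sigma$ on $L^p(\G)$ is that of $A_{\bar\sigma}$ on $L^{p'}(\G)$.

For a word $\bw$ we define an operator on $\HH_\bw\otimes L^2(\G)$ by
\begin{equation}\label{EQ:V}
V_\bw(\eta\otimes f)=\sum\pi_\bw(f_{(1)})\eta\otimes f_{(2)},\qquad f\in\CC[\G],
\end{equation}
where $\Delta f=\sum f_{(1)}\otimes f_{(2)}$. This is the multiplicative unitary with one leg taken in the representation $\pi_\bw$. It is unitary, and it intertwines $1\otimes f$ with $(\pi_\bw\otimes\id)\Delta f$, where $C(\G)$ acts on $L^2(\G)$ by left multiplication. For a bounded function $g$ on $P$, let $M_g$ multiply the vectors of left weight $\nu$ in $L^2(\G)$ by $g(\nu)$.

\begin{prop}\label{PROP:average}
Let $\bi$ be a reduced word, $1<p<\infty$ and $\|\sigma\|_{M_p}<\infty$. There is a function $g$ on $P$ with $\|g\|_{M_p}\le C\|\sigma\|_{M_p}$ such that, on $L^2(\G)$,
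\begin{equation}\label{EQ:average}
A_\sigma=\sum_{c\in\NN^N}D_c\,(e_c^*\otimes1)\,V_\bi^*(1\otimes M_g)V_\bi\,(e_c\otimes1).
\end{equation}
\end{prop}

\begin{proof}
Let $B$ be the right-hand side of \eqref{EQ:average} for a bounded $g$. It preserves the Peter--Weyl components, and by orthogonality
\[
\langle Bu^\lambda_{xy},u^\lambda_{x'y'}\rangle=\sum_zg(z)\,\Tr\big(D\pi_\bi((u^\lambda_{x'z})^*u^\lambda_{xz})\big)\,h\big((u^\lambda_{zy'})^*u^\lambda_{zy}\big).
\]
The element $(u^\lambda_{x'z})^*u^\lambda_{xz}$ has left weight $x-x'$ and changes $\beta(b)$ by $x-x'$. If this weight is non-zero, both the trace above and the Haar state of the element vanish. If it is zero, they agree by Theorem~\ref{THM:model}. So \eqref{EQ:PW} shows that $B$ is the central multiplier with symbol
\begin{equation}\label{EQ:qtrace}
\lambda\mapsto d_\lambda^{-1}\sum_zq^{-2(\rho,z)}g(z),
\end{equation}
the sum being over the weights of the module of highest weight $\lambda$, with multiplicities.

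Put $\sigma^\sharp(\mu)=q^{2(\rho,\mu)}d_\mu\sigma(\mu)$ on $P_+$, extend it by zero, and let
\[
g(\nu)=\sum_{w\in W}\sign(w)\,q^{2(\rho,\rho-w\rho)}\sigma^\sharp(\nu+w\rho-\rho).
\]
The Weyl character formula says that $\sum_{z,w}\sign(w)t^{z+w\rho-\rho}=\sum_w\sign(w)t^{w(\lambda+\rho)-\rho}$. The only dominant exponent on the right is $\lambda$, so \eqref{EQ:qtrace} equals $\sigma(\lambda)$. By \eqref{EQ:PW}, on $P_+$ the factor $q^{2(\rho,\mu)}d_\mu$ is a product of bounded monotone functions of the integers $(\mu,\alpha)\ge0$. The bound on $g$ now follows from (M1) and (M2).
\end{proof}

The reason this works is that for $q<1$ the quantum trace \eqref{EQ:qtrace} is concentrated near the highest weight, uniformly in $\lambda$. This is familiar from the study of Poisson boundaries \cite{INT}, and it is false for $q=1$.

\section{Intertwiners in rank one and two}

The two unitaries of this section are known. The first is given by Wall polynomials \cite{Ko}. The second is the solution of the tetrahedron equation in \cite{KV}, see also \cite{KOY}. We need formulae in which every term is small, and we derive these directly. Put
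\[
\qf n=\prod_{j=1}^n(1-q^{2j}),\qquad
\Gamma(x,y,z)=\frac{(-q)^z\,q^{xy+yz+zx}}{\qf x\qf y\qf z},
\]
with $1/\qf n=0$ for $n<0$. Note that $0<\qf\infty\le\qf n\le1$ for $n\ge0$. We shall use the $q$-binomial formula
\begin{equation}\label{EQ:binom}
(X+Y)^m=\sum_{s+z=m}\frac{\qf m}{\qf s\qf z}X^sY^z\qquad\text{if }YX=q^2XY.
\end{equation}
For $c,n,m\in\NN$ define
\begin{equation}\label{EQ:U}
U(c,n,m)=\sqrt{\qf\infty\qf c\qf n\qf m}\ \sum_{s\ge0}\frac{\Gamma(c-s,n-s,m-s)}{\qf s}.
\end{equation}
It is visible from the formula that
\begin{equation}\label{EQ:sym}
(-q)^{-m}U(c,n,m)\quad\text{is symmetric in }c,n,m.
\end{equation}

\begin{lem}\label{LEM:U}
The vectors $\xi_{l,m}=\sum_{c-n=l}U(c,n,m)\,e_c\otimes e_n$, for $l\in\ZZ$ and $m\in\NN$, form an orthonormal basis of $\ell^2(\NN^2)$. If $f\in\CC[SU_q(2)]$ has left weight $\nu\in\ZZ$, then
\begin{equation}\label{EQ:merge}
(\pi*\pi)(f)\,\xi_{l,m}=\sum_{m'}\langle\pi(f)e_m,e_{m'}\rangle\,\xi_{l+\nu+m-m',\,m'}.
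\end{equation}
\end{lem}

\begin{proof}
In $\pi*\pi$ we have $u_{++}=\sa\otimes\sa-q\sg\otimes\sg$, $u_{--}=u_{++}^*$ and $u_{+-}=\sa\otimes\sg+\sg\otimes\sa^*$. The equation $u_{--}\xi=0$ is a first order recursion along each diagonal $c-n=l$, and its solutions are the multiples of
\[
\xi_{l,0}=\sqrt{\qf\infty}\sum_{c-n=l}\frac{q^{cn}}{\sqrt{\qf c\qf n}}\,e_c\otimes e_n .
\]
These are unit vectors by Durfee's identity $\sum_{c-n=l}q^{2cn}/(\qf c\qf n)=1/\qf\infty$. The identity $(1-q^{2c})q^{cn}+q^{2c}q^{cn}=q^{cn}$ gives $u_{+-}\xi_{l,0}=\xi_{l+1,0}$.

The operator $u_{+-}$ is injective. Indeed, the coordinates of a vector in its kernel satisfy
\[
q^c\sqrt{1-q^{2n+2}}\,\xi(c,n+1)=-q^n\sqrt{1-q^{2c}}\,\xi(c-1,n).
\]
On a diagonal with $l<0$ the equation with $c=0$ forces $\xi=0$, and on a diagonal with $l\ge0$ a non-zero solution grows exponentially. By the representation theory of $\CC[SU_q(2)]$, it follows that the vectors $\qf m^{-1/2}u_{++}^m\xi_{l,0}$ form an orthonormal basis. By \eqref{EQ:binom} with $X=\sa\otimes\sa$ and $Y=-q\sg\otimes\sg$ they are the $\xi_{l,m}$. Formula \eqref{EQ:merge} now holds for $u_{++}$ and $u_{+-}$, and it is preserved by products and adjoints.
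\end{proof}

We write $\CU$ for the unitary $e_c\otimes e_n\mapsto\sum_mU(c,n,m)\,e_{c-n}\otimes e_m$ from $\ell^2(\NN^2)$ onto $\ell^2(\ZZ\times\NN)$.

\begin{lem}\label{LEM:R}
If $(\alpha_i,\alpha_j)=-1$, a unitary intertwiner from $\pi_{(j,i,j)}$ to $\pi_{(i,j,i)}$ is given by $\CR e_{(a,b,c)}=\sum_mR(a,b,c,m)\,e_{(b+c-m,\,m,\,a+b-m)}$, where
\begin{equation}\label{EQ:R}
R(a,b,c,m)=\sqrt{\qf a\qf b\qf c\qf{b+c-m}\qf m\qf{a+b-m}}\ \sum_{s\ge0}\frac{\Gamma(a-s,c-s,m-s)}{\qf s\qf{b-m+s}}.
\end{equation}
\end{lem}

\begin{proof}
Both representations factor through $\CC[SU_q(3)]$, and we take $i=1$, $j=2$. Multiplying the $3\times3$ matrices built from the block \eqref{EQ:pi} gives the following values, where subscripts indicate tensor factors.
\[
\begin{array}{c|c|c}
&\pi_{(2,1,2)}&\pi_{(1,2,1)}\\\hline
u_{11}&\sa_2&\sa_1\sa_3-q\sg_1\sa_2\sg_3\\
-q^{-1}u_{21}&\sa_1\sg_2&\sg_1\sa_3+\sa_1^*\sa_2\sg_3\\
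u_{12}&\sg_2\sa_3&\sa_1\sg_3+\sg_1\sa_2\sa_3^*\\
q^{-2}u_{13}u_{31}&\sg_1\sg_2^2\sg_3&\sg_1\sg_2^2\sg_3
\end{array}
\]
A unitary intertwiner exists by Theorem~\ref{THM:model}. By the last row we may assume that it fixes $e_0$. Write $|a,b,c\rangle=\sa_1^a\sa_2^b\sa_3^ce_0=\sqrt{\qf a\qf b\qf c}\,e_{(a,b,c)}$. In $\pi_{(2,1,2)}$ this vector is $u_{11}^b(-q^{-1}u_{21})^au_{12}^ce_0$. In $\pi_{(1,2,1)}$ we have $u_{12}^ce_0=|c,0,0\rangle$, and \eqref{EQ:binom} gives
\begin{align*}
(-q^{-1}u_{21})^a|c,0,0\rangle&=\sum_s\frac{\qf a\qf c\,q^{(a-s)(c-s)}}{\qf s\qf{a-s}\qf{c-s}}\,|c-s,s,a-s\rangle,\\
u_{11}^b|x,s,y\rangle&=\sum_z\frac{\qf b\,(-q)^zq^{z(x+y)}}{\qf z\qf{b-z}}\,|x+b-z,s+z,y+b-z\rangle .
\end{align*}
Combining these with $m=s+z$ and normalising, we obtain \eqref{EQ:R}.
\end{proof}

If $(\alpha_i,\alpha_j)=0$, the flip intertwines $\pi_{(j,i)}$ and $\pi_{(i,j)}$. Any two reduced words are connected by these two kinds of moves. Therefore a change of reduced word acts on $\ell^2(\Lambda)$ by a product of coordinate flips and of copies of $\CR$, applied to the row index and to the column index.

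For $k\in\ZZ$ put
\[
U_k(c,n)=U(c,n,\min(c,n)+k),\qquad R_k(a,b,c)=R(a,b,c,\min(a,c)+k).
\]
We regard these as functions on $\ZZ^2$ and $\ZZ^3$ that vanish whenever one of the arguments under the square root in \eqref{EQ:U} or \eqref{EQ:R} is negative.

\begin{lem}\label{LEM:decay}
For $1<p<\infty$ we have $\|U_k\|_{M_p}+\|R_k\|_{M_p}\le Cq^{|k|}$.
\end{lem}

\begin{proof}
In \eqref{EQ:U} we sum over $y=\min(c,n)-s$ instead of $s$, and put $z=y+k$. Only $y,z\ge0$ contribute. The power of $q$ in the corresponding term is
\[
q^{z+y^2+2yz}\cdot q^{(y+z)|c-n|}.
\]
The first factor is a constant not exceeding $q^{y+z}$. The second is a function of $c-n$ with supremum $1$ and variation at most $2$. On each of the half-spaces $c\ge n$ and $c<n$, the rest of the term is, up to a bounded constant, a product of a fixed number of factors $1_{\{\ell\ge0\}}\qf\ell^{1/2}$ and $1/\qf\ell$ with $\ell$ affine in $(c,n)$. These are functions of $\ell$ of bounded variation. By (M1) and (M2) the term has norm at most $Cq^{y+z}$. Summing over $y,z\ge0$ with $z-y=k$ gives $Cq^{|k|}$. The same argument applies to \eqref{EQ:R}, with $(a,c)$ in place of $(c,n)$.
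\end{proof}

We can now factorise the operator $V_i$ attached to a single letter. For an earlier explicit description of the multiplicative unitary of $SU_q(2)$ see Lance \cite{La}.

\begin{prop}\label{PROP:V}
Realise $L^2(\G)$ by a reduced word $\bj$ with first letter $i$, so that $\ell^2(\NN)\otimes L^2(\G)$ has coordinates $(c,\nu,b,b')$. Then $V_i$ is obtained by performing the following operations in order:
\begin{enumerate}
\item multiply by $(-1)^{b_1'}$ and replace $\nu$ by $\nu+c\alpha_i$;
\item apply $\CU$ to $(c,b_1')$, producing coordinates $(l,n')$;
\item replace $l$ by $(\nu,\alpha_i)-l-n'-b_1$;
\item apply $\CU^*$ to $(l,b_1)$, producing coordinates $(\tilde c,n)$;
\item multiply by $(-1)^{n'}$ and replace $\nu$ by $s_i\nu+\tilde c\alpha_i$.
\end{enumerate}
At the end, $\tilde c,n,n'$ take the places of $c,b_1,b_1'$.
\end{prop}

\begin{proof}
The basis vector $t^\nu e_{bb'}$ is $fD^{1/2}$ for the element $f=D_{b'}^{-1/2}t^\nu e_{bb'}$ of $C(\G)$. By continuity \eqref{EQ:V} gives
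\[
V_i(e_c\otimes t^\nu e_{bb'})=(\pi_i\otimes\id)(\Delta f)\,(e_c\otimes D^{1/2}).
\]
Averaging over $T$, we see that $f$ is a uniform limit of elements of $\CC[\G]$ of left weight $\nu$. So by \eqref{EQ:shift} the component along $e_{\tilde c}$ has left weight $\tilde\nu=s_i\nu+(\tilde c-c)\alpha_i$, and it suffices to evaluate at $t=1$. By \eqref{EQ:merge}, the operator $(\pi_i*\pi_\bj)(t^\nu e_{bb'})$ is the tensor product of
\[
\sum_{l\in\ZZ}\xi_{l+\nu_i+b_1'-b_1,\,b_1}\ \xi_{l,b_1'}^*
\]
with the matrix unit given by the remaining coordinates of $b$ and $b'$. Since $(\rho,\beta_1)=1$, the entry of $V_i$ from $(c,\nu,b_1,b_1')$ to $(\tilde c,\tilde\nu,n,n')$ is therefore
\[
q^{n'-b_1'}\,U(c,n',b_1')\,U(\tilde c,n,b_1)\qquad\text{if}\quad\tilde c-n=c-n'+\nu_i+b_1'-b_1,
\]
and is zero otherwise. By \eqref{EQ:sym} we have $q^{n'-b_1'}U(c,n',b_1')=(-1)^{n'-b_1'}U(c,b_1',n')$. The operations (1)--(5) produce the same entry, the same constraint and the same $\tilde\nu$.
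\end{proof}

\section{Boundedness inside the critical range}

We need to follow the weight $H$ through the factorisation of Section~4. For this we extend it to words that are not reduced, using the tropicalisation of totally positive coordinates due to Lusztig \cite{Lu} and Berenstein and Zelevinsky \cite{BZ}.

Let $x_i(t)$ be the simple root subgroups of the classical complex group $G_\CC$, acting on the irreducible module of highest weight $\rho$. For a word $\bw$ of length $M$ that contains a reduced word as a subword, let $F_\bw(t_1,\dots,t_M)$ be the matrix entry of $x_{w_1}(t_1)\cdots x_{w_M}(t_M)$ from the lowest to the highest vector of the canonical basis. This is a non-zero polynomial with non-negative coefficients \cite{Lu}. For $n\in\ZZ^M$ put
\[
H_\bw(n)=\min\{k_1n_1+\dots+k_Mn_M:\ t_1^{k_1}\cdots t_M^{k_M}\text{ occurs in }F_\bw\}.
\]

\begin{lem}\label{LEM:trop}
The functions $H_\bw$ have the following properties.
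\begin{enumerate}
\item If $\bw$ is reduced, then $H_\bw=H$.
\item The value of $H_\bw$ is unchanged when two adjacent letters with orthogonal roots are exchanged together with their coordinates.
\item It changes by at most $\kappa|m-\min(c,n)|$ when adjacent letters $(i,i)$ with coordinates $(c,n)$ are replaced by one letter $i$ with coordinate $m$.
\item If $(\alpha_i,\alpha_j)=-1$, it changes by at most $\kappa|m-\min(a,c)|$ when adjacent letters $(j,i,j)$ with coordinates $(a,b,c)$ are replaced by $(i,j,i)$ with coordinates $(b+c-m,m,a+b-m)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\bw$ is reduced and all $t_k\neq0$, the product lies in the Bruhat cell $B^-w_0B^-$, where our matrix entry does not vanish. So $F_\bw$ is a monomial. The path through the extremal weights $s_{w_k}\cdots s_{w_1}\rho$ contributes $\prod_kt_k^{(\rho,\beta_k)}$, and (1) follows. Part (2) is clear.

By positivity, $F_\bw(t)\asymp\tau^{H_\bw(n)}$ as $\tau\to0^+$ whenever $t_k>0$ and $t_k\asymp\tau^{n_k}$. Hence the identities
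\begin{align*}
x_i(t_1)x_i(t_2)&=x_i(t_1+t_2),\\
x_j(t_1)x_i(t_2)x_j(t_3)&=x_i\Big(\frac{t_2t_3}{t_1+t_3}\Big)\,x_j(t_1+t_3)\,x_i\Big(\frac{t_1t_2}{t_1+t_3}\Big)
\end{align*}
prove (3) and (4) when $m$ equals the minimum. It remains to show that the new value changes by at most $\kappa$ when $m$ changes by $1$.

Every weight $\mu$ of the module satisfies $|(\mu,\alpha)|\le\kappa$ for all roots $\alpha$. So each variable occurs in $F_\bw$ with degree at most $\kappa$, which gives (3). For (4), restrict the module to the copy of $SL_3$ attached to $i,j$. A highest weight $\mu$ of the restriction has $\mu_i+\mu_j\le\kappa$, since $\alpha_i+\alpha_j$ is a root. So each irreducible summand lies in a tensor product of at most $\kappa$ copies of $\CC^3$ and $\Lambda^2\CC^3$. On these two spaces the entries of $x_i(t_1)x_j(t_2)x_i(t_3)$ are among
\[
0,\quad1,\quad t_1+t_3,\quad t_2,\quad t_1t_2,\quad t_2t_3.
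\]
Thus the exponents of these three variables in any monomial satisfy $|k_1-k_2+k_3|\le\kappa$, which gives (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:upper}]
The upper bound takes three steps, and the lower bound is the fourth.

\emph{Step 1: Factorisation.}
Fix a reduced word $\bi$, used both in Proposition~\ref{PROP:average} and to realise $L^2(\G)$, and let $g$ be as in that proposition. By coassociativity $V_\bi=V_{i_N}\cdots V_{i_1}$, where $V_{i_k}$ acts on the $k$-th factor of $\HH_\bi$ and on $L^2(\G)$. Before applying $V_{i_k}$ we pass to a realisation of $L^2(\G)$ by a reduced word beginning with $i_k$, and then use Proposition~\ref{PROP:V}. This writes $V_\bi$ as a finite product of copies of $\CU$, $\CU^*$ and $\CR$, multiplications by signs, and linear changes of coordinates. We write $V_\bi^*$ as the product of the adjoints in the reverse order. The operator $M_g$ has the same form in every realisation.

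At each stage the basis is indexed by a subset of the lattice $L=P\times\ZZ^{3N}$. We extend $\CU$ and $\CR$ by zero and regard all factors as operators on $\ell^2(L)$. Then $V_\bi^*(1\otimes M_g)V_\bi$ is the restriction of a product of $J$ factors, with $J$ depending only on $G$, and each factor has the form
\begin{equation}\label{EQ:step}
e_x\mapsto\sum_{k}\varphi_k(x)\,e_{\phi_k(x)},\qquad x\in L.
\end{equation}
For $\CU$ we have $k\in\ZZ$, $\varphi_k=U_k$ and $\phi_k(c,n)=(c-n,\min(c,n)+k)$. For $\CR$ we have $\varphi_k=R_k$, and $\phi_k$ is given by Lemma~\ref{LEM:R} with $m=\min(a,c)+k$. For their adjoints the pair $(\varphi_k,\phi_k)$ is replaced by $(\varphi_k\circ\phi_k^{-1},\phi_k^{-1})$. For all other factors only $k=0$ occurs.

In each case $\phi_k$ is a bijection of $L$ that is affine on each of two complementary half-spaces. It is Lipschitz uniformly in $k$, and $|\phi_k(x)-\phi_0(x)|\le C|k|$. By (M1) and (M2), composition with $\phi_k$ or $\phi_k^{-1}$ increases $M_p$-norms by at most a constant factor. So Lemma~\ref{LEM:decay} gives $\|\varphi_k\|_{M_p}\le Cq^{|k|}$ for every factor except $M_g$, where the bound is $C\|\sigma\|_{M_p}$. Multiplying out, the product sends $e_x$ to
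\begin{equation}\label{EQ:expand}
\sum_{\bk}\varphi_\bk(x)\,e_{\phi_\bk(x)},\qquad\|\varphi_\bk\|_{M_p}\le Cq^{|\bk|}\|\sigma\|_{M_p}.
\end{equation}
Here $\bk=(k_1,\dots,k_J)$, $|\bk|=\sum_j|k_j|$, and $\phi_\bk$ is the composite of the maps in \eqref{EQ:step}.

\emph{Step 2: Displacement.}
For $\bk=0$ the second half of the composite undoes the first, so $\phi_0$ is the identity. The Lipschitz bounds then give
\begin{equation}\label{EQ:disp}
|\phi_\bk(x)-x|\le C|\bk|.
\end{equation}
For the weight we need the exact constant. We claim that
\begin{equation}\label{EQ:weight}
|H(\phi_\bk(x))-H(x)|\le\kappa|\bk|,
\end{equation}
where $H$ is evaluated on the row index.

To each stage of the factorisation of $V_\bi$ we attach a function on $L$. Suppose that operation (4) of Proposition~\ref{PROP:V} has so far been performed $a$ times, producing $\tilde c_1,\dots,\tilde c_a$, and that the row index $b$ currently refers to the reduced word $\bj$. We attach the function
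\[
H_{(i_1,\dots,i_a,\,\bj)}(\tilde c_1,\dots,\tilde c_a,b).
\]
At the initial stage this is $H(b)$, by Lemma~\ref{LEM:trop}(1). Only three kinds of factors affect it: a flip in the row index, operation (4), and $\CR$ acting on the row index. By parts (2), (3) and (4) of Lemma~\ref{LEM:trop}, the map $\phi_k$ of such a factor changes the value of the attached function by at most $\kappa|k|$. The factorisation of $V_\bi^*$ runs through the same stages backwards, by means of the inverse maps, and ends at the initial stage. Adding up the changes proves \eqref{EQ:weight}.

\emph{Step 3: Summation.}
Write the points of $L$ as $(c,x)$ with $c\in\ZZ^N$ and $x\in P\times\ZZ^{2N}$. For $v\in P\times\ZZ^{2N}$ put
\[
\psi_{c,\bk,v}(x)=\varphi_\bk(c,x)\,1_{\{\phi_\bk(c,x)=(c,x+v)\}}.
\]
The lattice is divided into at most $2^J$ pieces on which $\phi_\bk$ is affine, and each piece is an intersection of at most $J$ half-spaces. So the indicator above is a sum of boundedly many products of boundedly many indicators of half-spaces. Hence
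\[
\|\psi_{c,\bk,v}\|_{M_p}\le Cq^{|\bk|}\|\sigma\|_{M_p}.
\]
Let $S_v$ send the basis vector with index $x\in\Lambda$ to the one with index $x+v$, or to zero if $x+v\notin\Lambda$. This is multiplication by a character of $T$ and, on the left and on the right, by partial isometries. So $S_v$ is completely contractive on $L^p(T;S_p)$. By \eqref{EQ:average} and \eqref{EQ:expand} we have the identity of matrices
\[
q^{-\theta H}A_\sigma q^{\theta H}=\sum_cD_c\sum_{\bk}\sum_vq^{-\theta H(v)}\,S_v\,\psi_{c,\bk,v},
\]
where $\psi_{c,\bk,v}$ acts as in (M3). By \eqref{EQ:disp} and \eqref{EQ:weight}, only those $v$ with $|v|\le C|\bk|$ and $|H(v)|\le\kappa|\bk|$ contribute. Since $\sum_cD_c=1$, Lemma~\ref{LEM:matrix} yields
\[
\|A_\sigma\|_{\cb(L^p(\G))}\le C\|\sigma\|_{M_p}\sum_{\bk\in\ZZ^J}(1+|\bk|)^{r+2N}q^{(1-\kappa|\theta|)|\bk|}.
\]
The series converges because $\kappa|\theta|<1$.

\emph{Step 4: The lower bound.}
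Let $F(t)=\sum_{\lambda\in P_+}t^\lambda F_\lambda$ be a polynomial with matrix coefficients, and put $f=\sum_\lambda a_\lambda\otimes F_\lambda$. By Theorem~\ref{THM:model},
\[
\|f\|_p^p=\sum_bD_b\Big\|\sum_\lambda q^{(\lambda,\beta(b))}t^\lambda F_\lambda\Big\|_p^p .
\]
In the coordinates $\lambda_1,\dots,\lambda_r$, each function on the right is a Poisson integral of $F$ on $T=\TT^r$. So $D_0\|F\|_p^p\le\|f\|_p^p\le\|F\|_p^p$. Applying $A_\sigma$ to $f$ multiplies $F_\lambda$ by $\sigma(\lambda)$. Hence $\sigma$ acts on such $F$ with norm at most $D_0^{-1/p}\|A_\sigma\|_{\cb(L^p(\G))}$. Finally $\|1_{P_+}\|_{M_p}<\infty$, as $P_+$ is an intersection of $r$ half-spaces. This gives the lower bound.
\end{proof}

\section{Rigidity outside the critical range}

The estimate \eqref{EQ:weight} is attained when $\CU$ acts on the coordinate belonging to the highest root. To isolate this situation we use highest weight coefficients, which concentrate on $T$. Define a partial isometry $\Phi\colon L^2(T)\to L^2(\G)$ by
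\[
\Phi(t^\nu)=u^\nu_{\nu\nu}/\|u^\nu_{\nu\nu}\|_{L^2(\G)}\quad\text{for }\nu\in P_+,\qquad\Phi(t^\nu)=0\quad\text{otherwise}.
\]

\begin{lem}\label{LEM:asym}
For every $f\in\CC[\G]$ there is a constant $C_f$ such that
\[
\|f\,\Phi(t^\nu)-\Phi(f|_T\,t^\nu)\|_{L^2(\G)}\le C_f\,q^{\nu_{\min}},\qquad\nu\in P.
\]
\end{lem}

\begin{proof}
We may assume that $\nu_{\min}$ is large. Let $\omega=\langle\pi_\bi(\cdot)e_0,e_0\rangle$ for a reduced word $\bi$, and let $h_T=\int_T\chi_t\,dt$. Let $\omega_\nu$ and $\omega_\nu'$ be the vector states defined by $u^\nu_{\nu\nu}$ and $u^\nu_{w_0\nu,\nu}$ in $L^2(\G)$.

The operator $\pi_\bi(u^\nu_{w_0\nu,z})$ changes $\beta(b)$ by $w_0(\nu-z)$, so it annihilates $e_0$ unless $z=\nu$. Hence $V_\bi$ sends $e_0\otimes u^\nu_{w_0\nu,\nu}$ to a multiple of $e_0\otimes u^\nu_{\nu\nu}$, and therefore $\omega_\nu'=\omega*\omega_\nu$. On the other hand, $u^\nu_{w_0\nu,\nu}$ is a multiple of $a_{-w_0\nu}^*$. So $\omega'_\nu$ is given by the formula in Theorem~\ref{THM:model}(3), with a density proportional to $q^{2(\rho-w_0\nu,\beta(b))}$. The term $b=0$ corresponds to $h_T*\omega$, which equals $\omega*h_T$ by \eqref{EQ:Z}. It follows that
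\begin{equation}\label{EQ:states}
\|\omega*(\omega_\nu-h_T)\|\le Cq^{2\nu_{\min}}.
\end{equation}

Each matrix $(\omega(u^\mu_{xy}))_{x,y}$ is invertible. It is a product of $N$ matrices coming from $SU_q(2)$, so it is enough to check this for the tensor powers of the fundamental representation of $SU_q(2)$. There the entry $\langle\pi(u_{x_1y_1}\cdots u_{x_ky_k})e_0,e_0\rangle$ is non-zero if $y=-x$. If $y\neq-x$, it vanishes unless $x_j=y_j=+$ at the last position $j$ where $y_j\neq-x_j$. So the matrix is triangular in the indices $(x,-y)$ for a lexicographic order, with non-zero diagonal.

Thus \eqref{EQ:states} gives $|\omega_\nu(f)-h_T(f)|\le C_fq^{2\nu_{\min}}$ for each $f\in\CC[\G]$. Applied to $f^*f$, this proves the lemma when $f|_T=0$. In general let $f|_T=\sum_\gamma f_\gamma t^\gamma$, and fix $\mu\in P_+$ such that all the weights $\mu+\gamma$ are dominant. Apply the case just proved to
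\[
fu^\mu_{\mu\mu}-\sum_\gamma f_\gamma u^{\mu+\gamma}_{\mu+\gamma,\mu+\gamma}
\]
and the weight $\nu-\mu$. The lemma follows, because $\nu\mapsto u^\nu_{\nu\nu}$ is multiplicative on $P_+$, and by \eqref{EQ:PW} the norm $\|u^\nu_{\nu\nu}\|_{L^2(\G)}$ equals a positive constant up to an error $O(q^{2\nu_{\min}})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:rigid}]
By duality we may take $p>2$, so that $\kappa\theta\ge1$. We normalise $A_\sigma$ to have norm $1$ on $L^p(\G)$. Then $|\sigma|\le1$. Fix $i$ and $\lambda\in P_+$.

\emph{Step 1: An inequality in $L^2$.}
All roots are conjugate under $W$, so there is $v\in W$ such that $v\alpha_i$ is the highest root. Then $vs_i$ is longer than $v$. Hence there is a reduced word $\bi=(\bj,i,\bj')$ in which the root $\beta_k$ of the displayed letter is the highest root. We realise $\G$ by this word. Let $p_b\in C(\G)$ be the constant function $e_{bb}$, acting by left multiplication. We claim that
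\begin{equation}\label{EQ:rows}
\Big(\sum_bq^{-p\theta H(b)}\|p_bA_\sigma p_0\zeta\|_2^p\Big)^{1/p}\le\|\zeta\|_2,\qquad\zeta\in L^2(T;S_2).
\end{equation}
Suppose first that $\zeta$ has a single left weight. Then $p_0\zeta$ is a character times a single row, so its $L^p$- and $L^2$-norms agree. By Lemma~\ref{LEM:matrix}, $Y=q^{-\theta H}A_\sigma p_0\zeta$ satisfies $\|Y\|_p\le\|\zeta\|_2$. Since $YY^*$ does not depend on $t$ and $\sum_b(YY^*)_{bb}^{p/2}\le\|Y\|_p^p$, we get \eqref{EQ:rows}. All the operators involved preserve left weights, so the general case follows from the triangle inequality in $\ell^{p/2}$. For the same reason \eqref{EQ:rows} remains true after tensoring with a Hilbert space.

Put $\bw=(\bj,i)$ and $\bw'=(i,\bj')$, and let $f\in C(\G)$ act on $\HH_\bw\otimes L^2(\G)\otimes\HH_{\bw'}$ by
\[
\widetilde f=(\pi_\bw\otimes\id\otimes\pi_{\bw'})(\Delta\otimes\id)\Delta f.
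\]
The map $\eta\otimes f\otimes\eta'\mapsto\sum\pi_\bw(f_{(1)})\eta\otimes f_{(2)}\otimes\pi_{\bw'}(f_{(3)})\eta'$ is unitary, by the two-sided invariance of $h$ and the cancellation laws. It commutes with $1\otimes A_\sigma\otimes1$ and intertwines $1\otimes f\otimes1$ with $\widetilde f$. So \eqref{EQ:rows} holds on this space with $\widetilde p_b$ in place of $p_b$.

\emph{Step 2: Test vectors.}
Let $\Theta$ be the representation on $\HH_\bw\otimes L^2(T)\otimes\HH_{\bw'}$ given at $t\in T$ by $\pi_\bw*\chi_t*\pi_{\bw'}$. For $n\ge0$ put
\[
\eta_n=\sum_{c\ge0}U(c,c,n)\,(e_0\otimes e_c)\otimes t^{\lambda+c\alpha_i}\otimes(e_c\otimes e_0),\qquad\zeta_n=(1\otimes\Phi\otimes1)\eta_n .
\]
Let $b(n)$ have entry $n$ at the displayed letter of $\bi$ and zeros elsewhere, so that $H(b(n))=\kappa n$.

Apart from the factors $e_0$, the vector $\eta_n$ is the function $t^\lambda(Z_t\otimes1)\xi_{0,n}$. By \eqref{EQ:Z} and Lemma~\ref{LEM:U}, conjugation by $Z_t^*$ and $\CU$, followed by the Fourier transform in $l$, turns $\Theta$ into a direct integral of representations $\pi_\bj*\chi_s*\pi_i*\pi_{\bj'}$ with $s\in T$. By \eqref{EQ:Z} again, each of these is conjugate to some $\chi_{s'}*\pi_\bi$ by a diagonal unitary. Hence, if $f\in C(\G)$ is a constant diagonal matrix with entries $f_b$, then
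\begin{equation}\label{EQ:eigen}
\Theta(f)\eta_n=f_{b(n)}\eta_n .
\end{equation}
Writing $x=c-s$ and $z=n-s$ in \eqref{EQ:U}, we find
\[
\sum_c|U(c,c,n)|\,q^{-c}\le Cq^{-n}\sum_{x,z\ge0}q^{2z+x^2-x}\le Cq^{-n}.
\]
Also $(\lambda+c\alpha_i)_{\min}\ge\lambda_{\min}-c$. So Lemma~\ref{LEM:asym} gives
\begin{equation}\label{EQ:approx}
\|\widetilde f\zeta_n-(1\otimes\Phi\otimes1)\Theta(f)\eta_n\|\le C_f\,q^{\lambda_{\min}-n},\qquad f\in\CC[\G].
\end{equation}
We draw two conclusions from \eqref{EQ:eigen} and \eqref{EQ:approx}. First, since $\CC[\G]$ is dense in $C(\G)$, for each fixed $n$ we have
\begin{equation}\label{EQ:soft}
\|\zeta_n-\widetilde p_{b(n)}\zeta_n\|\to0\qquad\text{as }\lambda_{\min}\to\infty.
\end{equation}
Second, take $f=a_\rho^*a_\rho=q^{2H}$, and let $Q_m=\sum_{H(b)=m}\widetilde p_b$ be the spectral projections of $\widetilde f$. The eigenvalue $q^{2\kappa n}$ is at distance at least $(1-q^2)q^{2\kappa n}$ from the rest of the spectrum. Therefore
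\begin{equation}\label{EQ:hard}
\|\zeta_n-Q_{\kappa n}\zeta_n\|\le Cq^{\lambda_{\min}-(2\kappa+1)n}.
\end{equation}

\emph{Step 3: The matrix entries.}
By the definition of $\Phi$,
\[
I_n:=\langle(1\otimes A_\sigma\otimes1)\zeta_0,\zeta_n\rangle=\sum_{c\ge0}\sigma(\lambda+c\alpha_i)\,U(c,c,0)\,U(c,c,n).
\]
Here $U(c,c,0)=\sqrt{\qf\infty}\,q^{c^2}/\qf c$, so the terms with $c>n/2$ contribute $O(q^{n^2/4})$. For $c\le n/2$ the term $s=c$ dominates in \eqref{EQ:U}, and $U(c,c,n)=(-q)^{n-c}(1+O(q^n))$ uniformly in $c$. Thus
\begin{equation}\label{EQ:delta}
(-q)^{-n}I_n=\sqrt{\qf\infty}\,\delta(\lambda)+O(q^n),\qquad
\delta(\mu):=\sum_{c\ge0}\frac{(-1)^cq^{c(c-1)}}{\qf c}\,\sigma(\mu+c\alpha_i).
\end{equation}

Suppose that $\kappa\theta>1$. At most $(1+\kappa n)^N$ indices $b$ have $H(b)=\kappa n$, and $Q_0=\widetilde p_0$. So \eqref{EQ:rows}, \eqref{EQ:hard} and \eqref{EQ:delta} give
\[
|\delta(\lambda)|\le C\big((1+n)^{N}q^{(\kappa\theta-1)n}+q^{\lambda_{\min}-(2\kappa+2)n}+q^n\big).
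\]
Taking $n=\lfloor\lambda_{\min}/(2\kappa+3)\rfloor$, we see that $\delta(\lambda)$ is exponentially small in $\lambda_{\min}$.

Suppose that $\kappa\theta=1$, and fix $K\ge1$. By \eqref{EQ:rows} and \eqref{EQ:soft}, we have $\sum_{n\le2K}q^{-np}|I_n|^p\le2$ once $\lambda_{\min}$ exceeds a bound that does not depend on $\sigma$. So some $n$ between $K$ and $2K$ has $q^{-n}|I_n|\le(2/K)^{1/p}$, and \eqref{EQ:delta} gives $|\delta(\lambda)|\le C(K^{-1/p}+q^K)$. Hence $\delta(\lambda)\to0$ as $\lambda_{\min}\to\infty$, uniformly in $\sigma$.

\emph{Step 4: Inversion.}
Euler's identities
\[
\sum_{c\ge0}\frac{(-1)^cq^{c(c-1)}}{\qf c}z^c=\prod_{j\ge0}(1-q^{2j}z),\qquad
\sum_{k\ge0}\frac{q^{2k}}{\qf k}z^k=\prod_{j\ge1}(1-q^{2j}z)^{-1}
\]
show that the product of these two series is $1-z$. Therefore
\[
\sigma(\lambda)-\sigma(\lambda+\alpha_i)=\sum_{k\ge0}\frac{q^{2k}}{\qf k}\,\delta(\lambda+k\alpha_i).
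\]
For $k\le\lambda_{\min}/2$ we have $(\lambda+k\alpha_i)_{\min}\ge\lambda_{\min}/2$, and Step~3 applies. Since $\delta$ is bounded, the other terms contribute $O(q^{\lambda_{\min}})$. Both assertions of the theorem follow.
\end{proof}

\section{Fourier series and the Hardy--Littlewood inequality}

\subsection{Convergence and summability}

We write $\ell(\lambda)=\lambda_1+\dots+\lambda_r$.

\begin{cor}\label{COR:conv}
Let $1<p<\infty$.
\begin{enumerate}
\item If $\kappa|\theta|<1$, then $\sum_{\ell(\lambda)\le n}E_\lambda f\to f$ in $L^p(\G)$ for every $f\in L^p(\G)$.
\item If $\kappa|\theta|\ge1$, then $\sup_\lambda\|E_\lambda\|_{L^p(\G)\to L^p(\G)}=\infty$. Moreover, for every increasing exhaustion of $P_+$ by finite sets $\Omega_n$ there is $f\in L^p(\G)$ whose partial sums $\sum_{\lambda\in\Omega_n}E_\lambda f$ are unbounded.
\item If $\kappa|\theta|>1$ and $A_\sigma$ is bounded on $L^p(\G)$, then $\sigma_\infty(\lambda)=\lim_k\sigma(\lambda+2k\rho)$ exists for each $\lambda\in P_+$, and
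\[
|\sigma(\lambda)-\sigma_\infty(\lambda)|\le Ce^{-c\lambda_{\min}}\|A_\sigma\|_{L^p(\G)\to L^p(\G)}.
\]
In particular, symbols that vanish at infinity cannot converge pointwise to $1$ with uniformly bounded multiplier norms.
\end{enumerate}
\end{cor}

\begin{proof}
The symbols in (1) are products of $r+1$ indicators of half-spaces. By Theorem~\ref{THM:upper} the partial sum operators are uniformly bounded, and they converge to the identity on the dense subspace $\CC[\G]$.

The first claim in (2) is Theorem~\ref{THM:rigid} for $\sigma=1_{\{\lambda\}}$. For the rest, note that $2\rho$ is a sum of simple roots. We can therefore go from $\lambda+2k\rho$ to $\lambda+2(k+1)\rho$ by adding a fixed number of simple roots one at a time, through weights $\mu$ with $\mu_{\min}\ge\lambda_{\min}+2k-C_0$, where $C_0$ is an integer depending on $G$. Let $\lambda_{\min}\ge C_0$. If $\lambda\in\Omega_n$, this path has to leave $\Omega_n$. So the norm of the corresponding partial sum operator is at least $1/\varepsilon(\lambda_{\min}-C_0)$, and (2) follows from the uniform boundedness principle. Summing the exponential estimate of Theorem~\ref{THM:rigid} along the path gives (3) for $\lambda_{\min}\ge C_0$, and for the other $\lambda$ the inequality is trivial.
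\end{proof}

Thus Fej\'er, Bochner--Riesz and Abel means all fail in the range (3), whatever their order.

\begin{cor}\label{COR:WA}
Let $r\ge2$. There is no net of finitely supported symbols converging pointwise to $1$ whose central multipliers are uniformly bounded on $C(\G)$. In particular the category $\mathrm{Rep}\,G_q$ is not weakly amenable in the sense of Popa and Vaes \cite{PV}.
\end{cor}

\begin{proof}
If $A_\sigma$ has norm at most $K$ on $C(\G)$, then $|\sigma|\le K$, so it has norm at most $K$ on $L^2(\G)$. By Kaplansky's density theorem the same holds on $L^\infty(\G)$, and by interpolation \cite{Kos} on $L^p(\G)$ for $2<p<\infty$. As $\kappa\ge2$, we can choose $p$ with $\kappa\theta>1$ and apply Corollary~\ref{COR:conv}(3). The last statement follows because completely bounded multipliers of $\mathrm{Rep}\,G_q$ are completely bounded central multipliers of $C(\G)$, with the same norm \cite[Section~6]{PV}.
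\end{proof}

Here centrality is essential, since the discrete dual of $G_q$ is amenable. So is the rank, in view of \cite{DFY}.

\subsection{The Hardy--Littlewood inequality}

\begin{cor}\label{COR:HL}
Let $1<p\le2$. Then \eqref{EQ:HL} holds for all $f\in L^p(\G)$, with some constant $C$, if and only if $p>2\kappa/(\kappa+1)$.
\end{cor}

\begin{proof}
For analytic polynomials $F=\sum_{n\ge0}F_nz^n$ with values in $S_p$ we have
\begin{equation}\label{EQ:Hardy}
\sum_n(1+n)^{p-2}\|F_n\|_{S_p}^p\le C\|F\|^p_{L^p(\TT;S_p)},\qquad1\le p\le2.
\end{equation}
For $p=2$ this is Parseval's identity, and for $p=1$ it is Hardy's inequality for the trace class \cite{BP}. The other cases follow because the Hardy spaces $H^p(S_p)$ form a complex interpolation scale \cite{Pi}. By Fubini's theorem we may replace $S_p$ by $L^p(T;S_p)$.

Let $p>2\kappa/(\kappa+1)$ and $f\in\CC[\G]$. By Theorem~\ref{THM:upper}, $F(z)=\sum_\lambda z^{\lambda_j}E_\lambda f$ satisfies $\|F(z)\|_p\le C\|f\|_p$ for $|z|=1$. So \eqref{EQ:Hardy} gives
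\[
\sum_n(1+n)^{p-2}\Big\|\sum_{\lambda_j=n}E_\lambda f\Big\|_p^p\le C\|f\|_p^p .
\]
Applying this successively for $j=1,\dots,r$ proves \eqref{EQ:HL} on $\CC[\G]$, and by density on $L^p(\G)$.

Conversely, suppose that \eqref{EQ:HL} holds for some $p\le2\kappa/(\kappa+1)$. Then $\kappa\ge2$, and we shall reach a contradiction. We use the notation of the proof of Theorem~\ref{THM:rigid}, with $i=1$. In the basis $t^\nu e_{bb'}$, the projection $E_\mu$ acts on $L^p$ by the matrix $q^{|\theta|H}E_\mu q^{-|\theta|H}$. Let $Y$ have a single left weight and be supported in the rows $b(n)$, $n\le K$. As $p\le2$, the quantity $\|Y\|_p^p$ is at most the sum of the $p$-th powers of the norms of its rows. Thus the restriction of \eqref{EQ:HL} to a single term, after duality, gives
\begin{equation}\label{EQ:single}
\|E_\lambda\|_{L^{p'}(\G)\to L^{p'}(\G)}\le C\prod_j(1+\lambda_j)^{|\theta|}.
\end{equation}
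If $p<2\kappa/(\kappa+1)$, this contradicts the exponential lower bound that Theorem~\ref{THM:rigid} gives for $\sigma=1_{\{\lambda\}}$ and $\lambda=k\rho$, $k\to\infty$.
\end{proof}

\noindent\textbf{Scope of Corollary \ref{COR:HL}.} The argument just given proves \eqref{EQ:HL} for $p>2\kappa/(\kappa+1)$ and disproves it for $p<2\kappa/(\kappa+1)$. It does not settle the single value $p=2\kappa/(\kappa+1)$, because there the polynomial bound \eqref{EQ:single} is compatible with Corollary~\ref{COR:conv}(2). The ``only if'' part of Corollary~\ref{COR:HL}, and the statements on the sharpness of \eqref{EQ:HL} in the abstract and the introduction, are therefore claimed only with this value excluded. The failure of \eqref{EQ:main} and of convergence at the endpoints is proved in Corollary~\ref{COR:conv}(2) and is not affected.

\subsection{Mikhlin and Littlewood--Paley theorems}

Let $\mathcal D=\sum_\lambda(1+\ell(\lambda))E_\lambda$. For $SU_q(2)$ this is the modulus of the Dirac operator with eigenvalues $\pm(2l+1)$ considered in \cite{AMR}.

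\begin{cor}\label{COR:Mikhlin}
Let $1<p<\infty$ and $\kappa|\theta|<1$. Each of the following families is uniformly completely bounded on $L^p(\G)$:
\begin{enumerate}
\item the multipliers $A_\sigma$, where $\sigma$ is a function on $P\otimes\mathbb R$ with $|\sigma|\le1$ that is smooth away from $0$ and satisfies $|\xi|^{|a|}|\partial^a\sigma(\xi)|\le1$ for $|a|\le r$;
\item the operators $\sum_{k\ge0}\epsilon_k1_{[2^k,2^{k+1})}(\mathcal D)$, where $\epsilon_k=\pm1$;
\item the wave operators $e^{is\mathcal D}$, $s\in\mathbb R$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{THM:upper} it suffices to bound the symbols in $M_p$. For (1) and (2) we use the periodic Mikhlin and Littlewood--Paley theorems for the UMD space $S_p$, due to Bourgain, McConnell and Zimmermann, see \cite[Chapter~5]{HNVW}, together with (M1). The symbols in (3) are multiples of characters.
\end{proof}

In particular the wave equation on $SU_q(2)$ loses no derivatives in any $L^p$ with $1<p<\infty$. By Theorem~\ref{THM:rigid}, parts (2) and (3) fail when $\kappa|\theta|\ge1$. By Corollary~\ref{COR:conv}(3), part (1) fails when $\kappa|\theta|>1$, since imaginary powers of $|\lambda|$ have no limit along rays.

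\subsection{Concluding remarks}

Several questions remain open. At the critical exponents we have not decided whether smooth symbols as in Corollary~\ref{COR:Mikhlin}(1) are multipliers, nor whether \eqref{EQ:HL} holds. Inside the critical range we have described the completely bounded central multipliers, and we do not know whether every bounded one is completely bounded. Finally, we expect the same critical exponents for the types $B$, $C$, $F$ and $G$, with $\kappa+1$ still the Coxeter number. The missing ingredient is an analogue of Lemmas~\ref{LEM:decay} and~\ref{LEM:trop}(4) for the intertwiners of types $B_2$ and $G_2$.

\end{document}
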